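\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem*{rems*}{Remarks}
\numberwithin{equation}{section}
\newcommand{\hyp}{{\mathbb H}}
\newcommand{\real}{{\mathbb R}}
\newcommand{\comp}{{\mathbb C}}
\newcommand{\ints}{{\mathbb Z}}
\newcommand{\db}{\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ca}{{\mathcal A}}
\newcommand{\cb}{{\mathcal B}}
\newcommand{\cd}{{\mathcal D}}
\newcommand{\ce}{{\mathcal E}}
\newcommand{\chh}{{\mathcal H}}
\newcommand{\cm}{{\mathcal M}}
\newcommand{\co}{{\mathcal O}}
\newcommand{\cq}{{\mathcal Q}}

\begin{document}

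\title{The Ten Dry Martini Problem on the Hyperbolic Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a magnetic Schr\"odinger operator on the hyperbolic plane, with
smooth fields periodic under a surface group, never has Cantor spectrum. This
disproves the Ten Dry Martini conjecture of Carey, Hannabuss, Mathai and McCann
for smooth potentials, in every genus and at every irrational flux. Apart from
finitely many energies, which generalise the Landau levels, the spectrum is the
closure of a union of absolutely continuous bands. The proof sets a logarithmic
bound for the Hall conductivity against a lower bound for a Fuglede--Kadison
determinant, which we obtain from a Carleman estimate.
\end{abstract}

\maketitle

\section{Introduction}

The spectrum of an electron in a two dimensional crystal, placed in a
perpendicular magnetic field, is very sensitive to the flux through a unit cell.
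In the Euclidean plane a rational flux gives bands, while in Harper's model
every irrational flux gives a Cantor set. This last assertion is the Ten Martini
Problem, solved by Avila and Jitomirskaya \cite{AJ} and now known to be stable
under perturbation \cite{GJY}. Carey, Hannabuss, Mathai and McCann \cite{CHMM}
developed the non-commutative geometry of the quantum Hall effect for a crystal
with hyperbolic geometry. They found the same gap labels as in the Euclidean
plane, and conjectured that Cantor spectrum occurs as well. In this paper we
show that it does not.

We first describe the Hamiltonian. Let $\Sigma$ be a closed oriented surface of
genus $g>1$, with fundamental group $\Gamma$ and any smooth Riemannian metric.
By uniformisation its universal cover is the hyperbolic plane $\hyp$, carrying a
$\Gamma$-invariant metric conformal to the Poincar\'e metric. Let $\eta$ be a
smooth real 1-form on $\hyp$ such that $d\eta$ is $\Gamma$-invariant, and let
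$V$ be a smooth real $\Gamma$-invariant function. The Hamiltonian and its flux
are
$$H=(d-i\eta)^*(d-i\eta)+V,\qquad \theta=\frac1{2\pi}\int_\Sigma d\eta .$$
The model of \cite{CHMM} is the case of constant curvature and constant field.

It is shown in \cite{CHMM} that the trace of a gap projection lies in
$\ints+\theta\ints$, and that the coefficient of $\theta$ is proportional to the
Hall conductivity. For rational $\theta$ this forces a band structure, as in the
work of Br\"uning and Sunada \cite{BS}. The \emph{Ten Dry Martini Problem}
\cite[Section 9]{CHMM} is the conjecture that, for irrational $\theta$, some
such Hamiltonian has a spectrum which meets a compact interval in a Cantor set.
Marcolli and Mathai \cite{MM} restated it for orbifolds and general elliptic
operators. The algebra of observables offers no obstruction, since for
irrational $\theta$ it has projections of arbitrarily small trace, by the
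comparison theorem of \cite{RTV}. On the other hand, numerical work on
hyperbolic lattices shows no fractal structure \cite{St}. For operators of
finite range on such lattices, Bordenave \cite{Bo} has proved logarithmic
regularity of spectral measures, and Nachmias \cite{Na} has excluded eigenvalues
for regular tilings. These results do not bear on the existence of intervals in
the spectrum, and they have no direct continuous analogue, because $H$ can have
Landau levels.

Our main result (Theorem \ref{main}) is the following. \emph{If $\theta$ is
irrational, then
$$\spec(H)=\overline{\co}\cup\ce_0,$$
where $\ce_0$ is finite and $\co$ is an open set, of full Lebesgue measure in
$\spec(H)$, on which the spectrum is purely absolutely continuous with a
positive real analytic density of states.} In particular no compact interval
meets the spectrum in a Cantor set. We also show that arbitrarily weak
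potentials can open arbitrarily many gaps in a Landau level
(Proposition \ref{many}). So the theorem cannot come from a bound on the number
of gaps in terms of the size of $V$.

The proof has three parts. In Section 3 we show that an isolated cluster of
spectrum of width $\epsilon$ has Hall conductivity $O(\log 1/\epsilon)$. As in
\cite{BES}, the conductivity is controlled by a Sobolev norm of the spectral
projection. In the hyperbolic plane half a derivative suffices, and this norm
counts the channels which cross a geodesic. It will follow that an isolated
portion of the spectrum of measure zero is so thin that the density of states
has infinite logarithmic potential at each of its points.

In Section 4 we deal with Cantor sets of positive measure. We show that the
Green function satisfies a quadratic equation with compact linearisation, and
hence continues analytically at almost every energy. The models for this are the
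algebraic equations for Green functions on trees \cite{Ao} and the factorisation
of Green functions on Fuchsian groups \cite{GL}.

In Sections 5 and 6 we prove that the logarithmic potential is finite outside a
finite set of energies. We use Thomas's complex quasimomentum \cite{Th}, with
the harmonic Morse weights introduced for inverse problems by Bukhgeim
\cite{Bu} and by Guillarmou and Tzou \cite{GT}. For a large flux the estimate
degenerates to high order. We resolve this by Laplace transformations
\cite{NV}, \cite{FV}, applied only near the critical points of the weight. The
passage back to $H$ is a subharmonicity argument of the kind used in \cite{CS}
and \cite{Liu}.

Section 7 combines the three parts and describes what remains open.

\section{The twisted algebra and periodic line bundles}

Distances and half-planes always refer to the Poincar\'e metric of curvature
$-1$. We write $W^k$ for the $L^2$ Sobolev spaces, defined by $\Gamma$-invariant
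metrics and connections. The constant $C$ may change from line to line.

\subsection{The algebra of observables}
Fix a point $o$ in a bounded fundamental domain $F$, and put
$|\gamma|=d(o,\gamma o)$. The Hamiltonian commutes with the magnetic
translations $T_\gamma$, which form a projective representation of $\Gamma$.
Their commutant $\cm$ has the faithful normal trace $\tr X=\Tr(1_FX1_F)$.

Use the $T_\gamma$ to identify $L^2(\hyp)$ with $\ell^2(\Gamma)\otimes L^2(F)$.
Then $X\in\cm$ is a matrix of blocks $X(u,v)$, and $X(u,v)$ equals
$X(u^{-1}v):=X(1,u^{-1}v)$ up to a phase determined by the multiplier. Call $X$
\emph{finite} if all its blocks have finite rank and only finitely many
$X(\gamma)$ are non-zero. The norm closure $\cb$ of the finite elements is
$C^*_r(\Gamma,\sigma)\otimes{\mathcal K}$, where $\sigma$ is the multiplier
\cite{CHMM}.

Let $P(J)$ denote the spectral projections of $H$. The \emph{density of states}
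$\mu(J)=\tr P(J)$ is a locally finite measure. It has the same null sets as $P$,
so its support is $\spec(H)$.

We shall use two standard estimates. The rapid decay property of $\Gamma$
\cite{Jo}, applied to the norms of the blocks, gives an $s$ such that
\begin{equation}\label{RD}
\|X\|^2\le C\sum_\gamma(1+|\gamma|)^s\|X(\gamma)\|_{HS}^2 .
\end{equation}
Next, the inclusion $W^2\subset L^2$ is locally Hilbert--Schmidt. By the
Combes--Thomas estimate, the Hilbert--Schmidt norms of the blocks of
$(H+c)^{-1}$ therefore decay at any prescribed exponential rate once $c$ is
large. Given $\lambda$, we may thus choose $c$ so that
\begin{equation}\label{CT}
A=(H+c)^{-2}\quad\text{satisfies}\quad
\sum_\gamma e^{\lambda|\gamma|}\|A(\gamma)\|_{1}<\infty ,
\end{equation}
where $\|\cdot\|_1$ is the trace norm. Until Section 6 we fix $c$ with
$\lambda=2$.

\subsection{The first order system}
Call a holomorphic Hermitian line bundle on $\hyp$ \emph{periodic} if the action
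of $\Gamma$ lifts to it projectively. Its degree is the real number obtained by
integrating its Chern form over $\Sigma$. The canonical bundle $K$ has degree
$2g-2$, and the connection $d-i\eta$ defines a periodic bundle $L$ of degree
$\theta$.

Write $d\eta=B\,d{\rm vol}$, so that $H=2\db^*\db+B+V$. Choose a local
coordinate in which the metric is $\rho|dz|^2$, and a holomorphic frame $e$ of
$L$ with $|e|^2=h$. For $\psi=ae$ put $b=h\db a$. The equation $(H-E)\psi=0$
becomes
\begin{equation}\label{sys}
\db a=\beta b,\qquad \partial b=-Ua,\qquad\text{where }
\beta=1/h,\quad U=\tfrac14\rho h(E-V-B).
\end{equation}
Here $b$ is a section of $\overline{KL^{-1}}$, and $\beta$ and $U$ are real for
real $E$.

\begin{lemma}\label{bundle}
Let $N$ be a periodic line bundle, and let $\Pi$ be the projection onto its
holomorphic $L^2$ sections.
\begin{enumerate}
\item[(a)] If $\deg N<g-1$, then $\db$ is bounded below on $L^2$ sections of
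$N$.
\item[(b)] If $\deg N>g-1$, then $\Pi$ maps each $W^{-M}$ boundedly into each
$W^k$. Sections $a$ of $N$ and $b$ of $\overline{KN^{-1}}$ satisfy
$$\|a-\Pi a\|_{W^{-M}}\le C\|\db a\|_{W^{-M-1}},\qquad
\|b\|_{W^{-M}}\le C\|\partial b\|_{W^{-M-1}} .$$
\item[(c)] Let $\omega$ be a holomorphic 1-form on $\Sigma$ with simple zeros,
and let $\widetilde D\subset\hyp$ be the zero set of its lift. If
$\deg N<3(g-1)$, then every holomorphic $L^2$ section of $N$ satisfies
$\|f\|^2\le C\sum_{p\in\widetilde D}|f(p)|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Invariant changes of metric give equivalent norms. So we may use the
Poincar\'e metric and give $N$ the constant field $B=\deg N/(2g-2)<1/2$. Then
$2\db^*\db=\nabla^*\nabla-B$. The bottom of the spectrum of $\nabla^*\nabla$ is
$\frac14+B^2$ if $|B|\le\frac12$, and $|B|$ otherwise \cite{Com}. In both cases
it exceeds $B$.

(b) By (a), $\partial$ is bounded below on $\overline{KN^{-1}}$. Up to bundle
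isomorphisms this operator is the adjoint of $\db$ on $N$. Hence $\db\db^*$ is
invertible, on the whole Sobolev scale by ellipticity, and
$\Pi=1-\db^*(\db\db^*)^{-1}\db$. The assertions follow.

(c) Choose a section $u$, supported near $\widetilde D$, which is holomorphic
near each $p\in\widetilde D$ and has $u(p)=f(p)$ and
$\|u\|_{W^1}^2\le C\sum|f(p)|^2$. Now apply (a) to the section $(f-u)/\omega$ of
$NK^{-1}$.
\end{proof}

\section{A bound for the Hall conductivity}

In this section all energies lie in a fixed bounded set, on which the constants
may depend.

\subsection{Half-planes and the area cocycle}
Let $\Omega$ range over the half-planes in $\hyp$. Normalise the invariant
measure on them so that those containing $x$ but not $y$ have measure $d(x,y)$.
The bounded measurable families $X=(X_\Omega)$ of operators with
$X_{\gamma\Omega}=T_\gamma X_\Omega T_\gamma^*$ form a von Neumann algebra
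containing $\cm$. Since the measure is invariant,
$\int\Tr(1_FX_\Omega1_F)\,d\Omega$ is a trace on this algebra. We write
$\|\cdot\|_2$ for the corresponding Hilbert--Schmidt norm.

Let $\Lambda_\Omega$ be a fixed smooth function of the signed distance to
$\partial\Omega$. We take it to have values in $[0,1]$, to equal $1$ on
$\Omega$, and to vanish outside the unit neighbourhood of $\Omega$. Then
$\int|\Lambda_\Omega(x)-\Lambda_\Omega(y)|^2d\Omega=2d(x,y)+O(1)$. For
$X\in\cm$ this gives
\begin{equation}\label{crofton}
\|[\Lambda,X]\|_2^2=2w(X)+O(\tr X^*X),\qquad
w(X):=\sum_\gamma|\gamma|\,\|X(\gamma)\|_{HS}^2 .
\end{equation}

\begin{lemma}\label{label}
Let $Q$ be the spectral projection onto a bounded, relatively open and closed
subset of $\spec(H)$. Then $\tr Q=n+m\theta$ for some integers $n$, $m$ with
$$|m|\le C(\|[\Lambda,Q]\|_2^2+\tr Q).$$
\end{lemma}

\begin{proof}
Let $\ca\subset\cb$ be the closure of the finite elements in the norm
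$$\|X\|_\ca=\|X\|+(\tr X^*X)^{1/2}+\|[\Lambda,X]\|_2 .$$
We have $\|XY\|_\ca\le\|X\|\|Y\|_\ca+\|X\|_\ca\|Y\|$. So $\ca$ is stable under
the holomorphic functional calculus, and $K_0(\ca)=K_0(\cb)$. By \eqref{CT},
$A\in\ca$, and therefore $Q\in\ca$.

The area cocycle is
$$\tau_c(X_0,X_1,X_2)=\sum_{u,v}c(u,v)\Tr\big(X_0(1,u)X_1(u,v)X_2(v,1)\big),$$
where $c(u,v)$ is the oriented area of the triangle with vertices $o,uo,vo$.
Work in the disc model with $o=0$, and put
$k_u=((uo)^j/\sqrt j)_{j\ge1}\in\ell^2$. Then
$\langle k_u,k_v\rangle=-\log(1-\overline{uo}\,vo)$, so that
$$c(u,v)=\pm2\im\langle k_u,k_v\rangle,\qquad
\|k_u\|^2=2\log\cosh(|u|/2)\le|u| .$$
Each coordinate $j$ contributes to $\tau_c$ matrix coefficients of $X_1$ between
Hilbert--Schmidt columns. The Cauchy--Schwarz inequality therefore gives
$$|\tau_c(X_0,X_1,X_2)|\le2\,w(X_0)^{1/2}\|X_1\|\,w(X_2)^{1/2}.$$
Thus $\tau_c$ extends to $\ca$, and $|\tau_c(Q,Q,Q)|\le2w(Q)$.

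We now quote the index theorems of \cite[Sections 9 and 10]{CHMM}. Every class
in $K_0(\cb)$ is the twisted index of the Dirac operator with coefficients in a
virtual bundle on $\Sigma$. If this bundle has rank $m$, then, for a suitable
orientation, the trace of the class lies in $\ints+m\theta$. Its pairing with
$\tau_c$ is $m$ times a non-zero constant depending only on $g$. The lemma now
follows from \eqref{crofton}.
\end{proof}

\subsection{Counting channels}
The next lemma says that, to precision $\epsilon$, a small disc supports only
$O(\log1/\epsilon)$ independent solutions. Its proof is a form of the
Bers--Vekua similarity principle.

\begin{lemma}\label{local}
Every point has coordinate discs $\Delta'=\{|z|<r\}$ and $\Delta=\{|z|<5r\}$
with the following property. For all $E$ and $n\ge1$, the restriction map
$W^2(\Delta)\to W^1(\Delta')$ is a sum $R+R'$, where $R$ has rank at most $2n$
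and
$$\|R'\psi\|_{W^1(\Delta')}\le
C\big(2^{-n}\|\psi\|_{L^2(\Delta)}+\|(H-E)\psi\|_{L^2(\Delta)}\big).$$
\end{lemma}

\begin{proof}
For small $r$ the Dirichlet problem for $H-E$ on $\Delta$ is uniquely solvable.
Subtracting its solution, we reduce to the case $(H-E)\psi=0$. Let $(a,b)$ be
the corresponding solution of \eqref{sys}. If $a$ and $b$ both vanish to order
$k$ at $0$, the equations force their Taylor terms of degree $k$ to be multiples
of $z^k$ and $\bar z^k$ respectively. So the solutions vanishing to order $n$
form a closed subspace of codimension at most $2n$.

For such a solution, $a'=a/z^n$ and $b'=b/\bar z^n$ are bounded. They satisfy
$|\db a'|\le C|b'|$ and $|\partial b'|\le C|a'|$, with $C$ independent of $n$.
The Cauchy transform on $\{|z|\le4r\}$ has norm $O(r)$ on bounded functions.
Subtract Cauchy transforms from $a'$ and $\overline{b'}$ and apply the maximum
principle. For small $r$, this bounds $|a'|+|b'|$ on that disc by a constant
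times its maximum on the boundary. Hence
$|a|+|b|\le C2^{-n}\|\psi\|_{L^2(\Delta)}$ for $|z|\le2r$. The interior elliptic
estimate finishes the proof.
\end{proof}

\begin{prop}\label{channels}
Let $0<\epsilon\le\frac12$. Put $P=P([E-\epsilon,E+\epsilon])$ and
$P'=P(\{t:|t-E|\ge2\epsilon\})$. Then
$\|P'\Lambda P\|_2^2\le C\log(1/\epsilon)$.
\end{prop}

\begin{proof}
Put $Y=P'\Lambda P$ and $G=(H-E)^{-1}P'$, so that $\|Y\|\le1$ and
$\|G\|\le1/2\epsilon$. We have
$$Z:=G[H,\Lambda]P=Y-GY(H-E)P .$$
Since $\|G\|\,\|(H-E)P\|\le\frac12$, it follows that $\|Z\|\le\frac32$. Summing
a Neumann series gives $\|Y\|_2\le2\|Z\|_2$.

Cover $\Sigma$ by finitely many discs $\Delta'$ as in Lemma \ref{local}, and
lift them, together with a subordinate partition of unity. The operator
$[H,\Lambda_\Omega]$ has order one and bounded coefficients. On a given disc it
vanishes except for $\Omega$ in a set of bounded measure. Applying
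Lemma \ref{local} equivariantly on each disc, we obtain $[H,\Lambda]P=R_1+R_2$.
Here the range projection of $R_1$ has trace at most $Cn$, and
$$\|R_2\|_2^2\le C\big(4^{-n}\tr P+\tr((H-E)^2P)\big)\le C(4^{-n}+\epsilon^2).$$
Take $n=\lceil\log_2(1/\epsilon)\rceil$, so that $\|GR_2\|_2\le C$. The range
projection $e$ of $GR_1$ also has trace at most $Cn$. Therefore
$$\|Z\|_2^2=\|eZ\|_2^2+\|(1-e)GR_2\|_2^2\le\tfrac94Cn+C. \qedhere$$
\end{proof}

\begin{thm}\label{hall}
Let $0<\epsilon\le\frac12$.
\begin{enumerate}
\item[(a)] If there is no spectrum in $\{t:\epsilon<|t-E|<2\epsilon\}$, then
$\mu([E-\epsilon,E+\epsilon])=n+m\theta$ with $|m|\le C\log(1/\epsilon)$.
\item[(b)] At most $C\log^2(1/\epsilon)$ gaps of length at least $\epsilon$ meet
a given bounded interval.
\end{enumerate}
\end{thm}

\begin{proof}
For any projection $Q\in\cm$ we have
$\|[\Lambda,Q]\|_2^2=2\|(1-Q)\Lambda Q\|_2^2$. So (a) follows from
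Lemma \ref{label} and Proposition \ref{channels}.

For (b), let $E_1$ be the left endpoint of such a gap, and put
$Q=P((-\infty,E_1])$. Cover the spectrum up to $E_1$ by $O(\log1/\epsilon)$
intervals $[E-\epsilon',E+\epsilon']$ with $\epsilon/2\le\epsilon'\le\frac12$
and $E+2\epsilon'\le E_1+\epsilon/2$. Summing Proposition \ref{channels} over
these intervals, we find that $\tr Q=n+m\theta$ with
$|m|\le C\log^2(1/\epsilon)$. The numbers $\tr Q$ are bounded, and they are
different for different gaps. So each $m$ occurs a bounded number of times.
\end{proof}

\section{The spectrum at almost every energy}

In this section we work with the bounded operator $A$ and its resolvent
$R_\zeta=(A-\zeta)^{-1}$.

\subsection{A quadratic equation for the Green function}
For $\delta\ge0$ let $\chh_\delta$ be the Hilbert space of formal invariant
matrices with
$$\|X\|_\delta^2=\sum_\gamma e^{-2\delta|\gamma|}\|X(\gamma)\|_{HS}^2<\infty .$$
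Let $|X|_\delta\le\|X\|_\delta$ be defined in the same way, using the operator
norms of the blocks.

For $\gamma\ne1$ take the disc coordinate $z$ centred at the midpoint of
$[o,\gamma o]$, with $z(o)=\tanh(|\gamma|/4)$. Put
$\Lambda_\gamma(u)=\re z(uo)/2z(o)$, so that
$\Lambda_\gamma(1)-\Lambda_\gamma(\gamma)=1$. Define
$$\cq(X,Y)(\gamma)=-\sum_{u,v}(\Lambda_\gamma(u)-\Lambda_\gamma(v))
X(1,u)A(u,v)Y(v,\gamma),$$
and set $\cq(X,Y)(1)=0$. The identity
$[\Lambda_\gamma,R_\zeta]=-R_\zeta[\Lambda_\gamma,A]R_\zeta$ shows that
\begin{equation}\label{ric}
R_\zeta(\gamma)=\cq(R_\zeta,R_\zeta)(\gamma)\qquad(\gamma\ne1).
\end{equation}

\begin{lemma}\label{bilinear}
If $0<\delta_1,\delta_2\le\frac14$, then
$\|\cq(X,Y)\|_{(\delta_1+\delta_2)/2}\le C|X|_{\delta_1}|Y|_{\delta_2}$.
\end{lemma}

\begin{proof}
Write $\gamma=mm'$, with $mo$ at bounded distance from the midpoint. Then $|m|$
and $|m'|$ are $|\gamma|/2+O(1)$. The gradient of $z$ decays like $e^{-d}$ at
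distance $d$ from the midpoint. Hence
$$|\Lambda_\gamma(mu)-\Lambda_\gamma(mv)|\le Ce^{-|u|/2}e^{-|v|/2}e^{|u^{-1}v|}.$$
By \eqref{CT} and Young's inequality,
$$\|\cq(X,Y)(\gamma)\|_{HS}^2\le
C\sum_ue^{-|u|}\|X(mu)\|^2\ \sum_ve^{-|v|}\|Y(v^{-1}m')\|^2 .$$
The map $\gamma\mapsto(m,m')$ is injective, and
$(\delta_1+\delta_2)|\gamma|=2\delta_1|m|+2\delta_2|m'|+O(1)$. So it is enough
to prove that, for $0<\delta\le\frac14$ and $x\in\Gamma$,
$$\sum_{mu=x}e^{-2\delta|m|-|u|}\le Ce^{-2\delta|x|}.$$
Consider the points $mo$ whose distance from the segment $[o,xo]$ is $k+O(1)$,
and whose nearest point on it is at distance $j+O(1)$ from $o$. There are
$O(e^k)$ of them, and they have $|m|=j+k+O(1)$ and $|u|=|x|-j+k+O(1)$. The sum
is therefore at most
$C\sum_{j\le|x|}e^{-2\delta j-(|x|-j)}\sum_ke^{-2\delta k}$, as required.
\end{proof}

\subsection{Analytic continuation}

\begin{thm}\label{ae}
Let $\co\subset\spec(H)$ be the open set of energies near which $\mu$ has a
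positive real analytic density. Then $\spec(H)\setminus\co$ has Lebesgue measure
zero.
\end{thm}

\begin{proof}
For $\im\zeta>0$ put $X_\zeta=R_\zeta+\zeta^{-1}=\zeta^{-1}AR_\zeta\in\chh_0$.
We first show that $X_\zeta$ has boundary values. For $X\ge0$ we have
$|\tr(Y^*X)|\le\|Y\|\tr X$. By \eqref{RD} and duality,
$\|X\|_{1/8}\le C\tr X$. So $J\mapsto A1_J(A)$ is an $\chh_{1/8}$-valued measure
of finite variation, and $\zeta X_\zeta$ is its Cauchy transform. The Cauchy
transform of such a measure has boundary values in norm almost everywhere; this
is a consequence of the Birman--Entina theorem \cite[Section 6.1]{Ya}. Thus for
almost every $s>0$ the limit $X_s=\lim_{y\downarrow0}X_{s+iy}$ exists in
$\chh_{1/8}$. Fix such an $s$.

We have $AR_\zeta A=A+\zeta+\zeta^2R_\zeta$. Together with \eqref{ric}, this
shows that $X_\zeta$ is a fixed point of
$$\Theta_\zeta(X)=\zeta^{-2}\Big(A\big(X_1+\cq(X-\zeta^{-1},X-\zeta^{-1})\big)A
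-A-\zeta^{-1}A^2\Big),$$
where $X_1$ is the block diagonal part of $X$. By Lemma \ref{bilinear}, $\Theta$
is a holomorphic map from $(\comp\setminus\{0\})\times\chh_{1/4}$ to
$\chh_{1/4}$.

At a point $X\in\chh_{1/8}$ the derivative $\Theta_\zeta'(X)$ is compact.
Indeed, by Lemma \ref{bilinear}, it is a bounded map $\chh_{1/4}\to\chh_{3/16}$
followed by $Y\mapsto AYA$. The latter is compact from $\chh_{3/16}$ to
$\chh_{1/4}$, as one sees by approximating $A$ by finite elements. Moreover
$\|\Theta_\zeta'(X_\zeta)\|\to0$ as $\zeta\to\infty$. By the analytic Fredholm
theorem, $1-\Theta_\zeta'(X_\zeta)$ is invertible for all $\zeta$ outside a
discrete subset of the upper half-plane.

Since $1-\Theta_s'(X_s)$ is Fredholm, the Lyapunov--Schmidt reduction identifies
the solutions $(\zeta,X)$ of $X=\Theta_\zeta(X)$ near $(s,X_s)$ with an analytic
set $Z$ in a finite dimensional ball. After shrinking the ball, $Z$ has finitely
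many irreducible components. Each one dimensional component on which $\zeta$ is
non-constant has a Puiseux parametrisation. For small $y>0$ outside a discrete
set, the implicit function theorem shows that near $(s+iy,X_{s+iy})$ the set $Z$
is the graph of $\zeta\mapsto X_\zeta$. So a piece of this graph lies in such a
component.

Let $\nu$ be the image of $\mu$ under $E\mapsto(E+c)^{-2}$. The functional
$X\mapsto\tr(AX)$ is continuous on $\chh_{1/4}$. It follows that
$$\zeta\tr(AX_\zeta)=\int\frac{t^2\,d\nu(t)}{t-\zeta}$$
agrees on an open set with a convergent power series in $(\zeta-s)^{1/p}$, for
some $p$. By the identity theorem it does so on an upper half-disc centred at
$s$. Hence $\nu$ is absolutely continuous near $s$. On each side of $s$ its
density is a convergent series in $|t-s|^{1/p}$, which is either identically
zero or positive close to $s$. So almost every point of $\spec(H)\setminus\co$
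is isolated in that set, and the set is null.
\end{proof}

\section{A Carleman estimate}

In this section we prove the following theorem. Its hypothesis holds whenever
$\theta$ is irrational.

\begin{thm}\label{carleman}
Suppose that $\theta\notin(g-1)+(2g-2)\ints$. There is a finite set
$\ce\subset\real$ such that, for each real $E\notin\ce$, there is a real
harmonic function $\phi$ on $\hyp$, with $\Gamma$-invariant differential, for
which
\begin{equation}\label{carl}
\|\psi\|\le C\|e^{\phi}(H-E)e^{-\phi}\psi\|\qquad(\psi\in W^2).
\end{equation}
\end{thm}

Let $S$ be a real harmonic function with invariant differential. Take a
holomorphic $\Phi$ with $\im\Phi=-S/2$, and put $\phi=\re\Phi$. Multiplying $a$
by $e^\Phi$ and $b$ by $e^{\bar\Phi}$ turns \eqref{sys} into
\begin{equation}\label{tw}
\db a=e^{-iS}\beta b,\qquad\partial b=-e^{iS}Ua .
\end{equation}
Thus the exponential weight becomes an oscillating coupling.

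After complex conjugation we may assume that $\theta\ge0$. If $\theta>g-1$, put
$N=L$. If $\theta<g-1$, put $N=KL^{-1}$ and replace $(a,b,\beta,U)$ by
$(\bar b,\bar a,-U,-\beta)$, which preserves the form of \eqref{tw}. In both
cases $a$ is a section of $N$, and there is a unique integer $r\ge0$ such that
$$N_r=NK^{-r}\quad\text{satisfies}\quad g-1<\deg N_r<3(g-1).$$
In the second case $r=0$. Parts (b) and (c) of Lemma \ref{bundle} both apply to
$N_r$.

\subsection{The choice of phase}
We shall need to prescribe the values of $e^{iS}$ at the critical points of the
leading part of $S$.

\begin{lemma}\label{phase}
There is a holomorphic 1-form $\omega$ on $\Sigma$, with simple zeros forming a
set $D$, which has the following property. Put $S_0=2\re\int\omega$. Given signs
$(s_p)_{p\in D}$, there are real harmonic functions $S=S_\kappa$ on $\hyp$, for
$\kappa=1,2,\dots$, such that $e^{iS}$ is $\Gamma$-invariant, $dS-\kappa\,dS_0$
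is bounded uniformly in $\kappa$, and
\begin{equation}\label{sector}
\re\big(e^{-i\pi/4}s_pe^{iS(p)}\big)\ge\tfrac12\qquad(p\in D).
\end{equation}
\end{lemma}

\begin{proof}
Let ${\mathcal G}\subset U(1)^D$ be the closure of the group of restrictions
$e^{iS}|_D$ of harmonic maps $S:\Sigma\to\real/2\pi\ints$. By Abel's theorem, a
character $(n_p)$ which is trivial on ${\mathcal G}$ defines a principal divisor
$\sum n_pp$.

In a small ball of forms with simple zeros, the zeros depend holomorphically on
$\omega$. For each $(n_p)$ with sum zero, so does the image of $\sum n_pp$ in
the Jacobian. By Baire's theorem we can choose $\omega$ so that every principal
divisor supported in $D$ remains principal as $\omega$ varies. Differentiating
along $\omega+t\alpha$ gives
$$\sum_{p\in D}n_p\operatorname{Res}_p(\alpha\alpha'/\omega)=0
\qquad\text{for all holomorphic 1-forms }\alpha,\alpha' .$$

Suppose that $\Sigma$ is not hyperelliptic. By Noether's theorem \cite{GH} the
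products $\alpha\alpha'$ span the holomorphic quadratic differentials. The
residues therefore span all vectors with sum zero. So $(n_p)$ is constant, hence
zero, and ${\mathcal G}=U(1)^D$.

Suppose that $\Sigma$ is hyperelliptic, with involution $\iota$. Then $D$
consists of $g-1$ pairs $\{p,\iota p\}$. Take $\alpha=\alpha'$ vanishing on
every pair except a given one. The two remaining residues are opposite and
non-zero, so $n_p=n_{\iota p}$. Hence ${\mathcal G}$ contains every $t$ with
$t_pt_{\iota p}=1$ for all $p$.

In either case there is $t\in{\mathcal G}$ with $s_pt_p\in\{1,i\}$ for all $p$.
In the hyperelliptic case, take $t_p=t_{\iota p}=s_p$ if the two signs agree,
and $t_p=is_p$, $t_{\iota p}=is_{\iota p}$ if they differ. The harmonic forms
with periods in $2\pi\ints$ form a lattice, so we can find $S$ with $e^{iS}$
invariant and $dS-\kappa\,dS_0$ bounded. Since ${\mathcal G}$ is compact, adding
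one of finitely many fixed harmonic maps brings $e^{iS}|_D$ within $1/10$ of
$t$.
\end{proof}

Fix such an $\omega$, and let $\widetilde D\subset\hyp$ be the lift of $D$. In a
local coordinate we also write $\omega$ for the coefficient $\partial S_0$.

\subsection{Laplace transformations}
Choose a coordinate and a holomorphic frame of $N$ near each $p\in D$, and
transport them to all the lifts of $p$. Put $\beta_0=\beta$ and $U_0=U$. As long
as $U_j(p)\ne0$, define near $p$
$$\beta_{j+1}=1/U_j,\qquad
U_{j+1}=U_j\big(\beta_jU_j+\partial\db\log|U_j|\big).$$
Let $\ce$ be the set of real $E$ for which $U_j(p)=0$ for some $p\in D$ and some
$j\le r$.

This set is finite. If $\theta<g-1$, then $r=0$ and $U_0=-1/h$, so it is empty.
Otherwise each $U_j(p)$ is a rational function of $E$. As $E\to\infty$,
induction gives $\beta_jU_j=\rho E/4+O(1)$ with all derivatives, so this
rational function is not identically zero.

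Fix $E\notin\ce$. Let $\Delta$ be the union of the lifts of small disjoint discs
about the points of $D$, on which $U_0,\dots,U_r$ do not vanish. Given a
solution $(a_0,b_0)$ of \eqref{tw}, define on $\Delta$
\begin{equation}\label{lap1}
a_{j+1}=e^{-iS}b_j/U_j,\qquad
b_{j+1}=(\db-\db\log|U_j|-i\db S)\,b_j .
\end{equation}
Since $S$ is harmonic, differentiation shows that $(a_{j+1},b_{j+1})$ solves
\eqref{tw} with coefficients $\beta_{j+1},U_{j+1}$, and that
\begin{equation}\label{lap2}
a_j=-(\partial+\partial\log|U_j|+i\partial S)\,a_{j+1}.
\end{equation}

\subsection{Asymptotic notation}
Let $s_p$ be the sign of $U_r(p)$, and take $S=S_\kappa$ from Lemma \ref{phase}.
Suppose, for a contradiction, that \eqref{carl} fails for every $\kappa$.

For fixed $\kappa$, the operator $H_\phi-E=e^\phi(H-E)e^{-\phi}$ then has a
normalised approximate null sequence. Applying $(E+c')^k(H_\phi+c')^{-k}$ with
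$c'$ large, we can make the errors tend to zero in $W^{2k}$. We thus obtain
pairs $(a,b)$, depending on $\kappa$, with
$$\|a\|+\|b\|=1,$$
which solve \eqref{tw} up to errors that are $O(\kappa^{-s})$ in $W^k$ for all
$s$ and $k$. Such errors affect nothing below, and we omit them. By ellipticity,
every section constructed from $(a,b)$ below is polynomially bounded in $\kappa$
in each Sobolev norm, locally on its domain.

Let $G\subset\hyp$ be open and $\Gamma$-invariant, and let $n$ be a real power
of $\kappa$. We write $u=O_{W^k}(n)$ on $G$ if $\|\chi u\|_{W^k}=O(n)$ for every
smooth invariant cutoff $\chi$ supported in $G$. We write $u=O_w(n)$ if this
holds for some $k$, which may be negative and may depend on $\chi$. The symbol
$\cd$ denotes any differential operator of fixed order whose coefficients, with
all their derivatives, are bounded uniformly in $\kappa$ on the support of each
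such $\chi$. These operators preserve $O_w(n)$. By iteration,
\begin{equation}\label{iter}
u=O_w(n)+\kappa^{-1}\cd u\quad\Longrightarrow\quad u=O_w(n).
\end{equation}

\begin{lemma}\label{interior}
\begin{enumerate}
\item[(a)] If $u=O_{W^1}(n)$, then $e^{iS}u=O_{W^{-1}}(\kappa^{-3/4}n)$.
\item[(b)] Let $(a,b)$ be a polynomially bounded solution on $G$ of a system of
the form \eqref{tw}. If $a=O_w(n)$ and $b=O_w(\kappa^{-3/4}n)$, then
$a=O_{W^1}(n)$ and $b=O_{L^2}(\kappa^{-3/4}n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $v$ be supported in a coordinate disc centred at a zero of $\omega$. Cut
$v$ off smoothly at radius $\epsilon=\kappa^{-1/2}$, and integrate by parts in
the outer region. By H\"older's inequality,
\begin{align*}
\Big|\int e^{i\kappa S_0}v\Big|
&\le C\int_{|z|<2\epsilon}|v|+\frac C\kappa\int_{|z|>\epsilon}
\Big(\frac{|\nabla v|}{|z|}+\frac{|v|}{|z|^2}\Big)\\
&\le C\kappa^{-3/4}\big(\|v\|_{L^4}+\|\nabla v\|_{L^{4/3}}\big).
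\end{align*}
On discs containing no zero a single integration by parts gives the same bound.
If $v$ is a product of two $W^1$ functions, the last bracket is bounded by a
multiple of the product of their norms. The factor $e^{i(S-\kappa S_0)}$ has
uniformly bounded derivatives. Summing over the discs proves (a).

(b) Suppose that $a=O_{W^1}(n')$ with $n'\ge n$. By (a),
$\partial b=O_{W^{-1}}(\kappa^{-3/4}n')$. The interior estimate for $\partial$
gives $b=O_{L^2}(\kappa^{-3/4}n')$. The one for $\db$ then gives
$a=O_{W^1}(n+\kappa^{-3/4}n')$. Now iterate, starting from the polynomial bound.
\end{proof}

\subsection{Proof of Theorem \ref{carleman}}
Define
\begin{align*}
a^\sharp&=(-i\kappa)^ra_r,&b^\sharp&=(-i\kappa)^rb_r&&\text{on }\Delta,\\
a^\flat&=\omega^{-r}a,&b^\flat&=(-i\kappa)^{2r}\bar\omega^rb
&&\text{on }\hyp\setminus\widetilde D .
\end{align*}
We regard these as sections of $N_r$ and $\overline{KN_r^{-1}}$. By \eqref{lap1}
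and \eqref{lap2},
\begin{equation}\label{match}
a^\flat=a^\sharp+\kappa^{-1}\cd a^\sharp,\qquad
b^\sharp=b^\flat+\kappa^{-1}\cd b^\flat
\qquad\text{on }\Delta\setminus\widetilde D .
\end{equation}
Let $\chi$ be an invariant cutoff, supported in $\Delta$ and equal to $1$ near
$\widetilde D$. Define global sections
$$\hat a=\chi a^\sharp+(1-\chi)a^\flat,\qquad
\hat b=\chi b^\sharp+(1-\chi)b^\flat .$$
For a power $n$ of $\kappa$, consider the statement
\begin{equation}\label{hyp}
\hat a=O_w(n),\qquad\hat b=O_w(n/\kappa)\qquad\text{on }\hyp .
\end{equation}
It holds when $n$ is a large power. We shall prove that it implies the same
statement with $\kappa^{-1/4}n$ in place of $n$. Note first that, by
\eqref{iter} and \eqref{match}, it gives $a^\sharp,a^\flat=O_w(n)$ and
$b^\sharp,b^\flat=O_w(n/\kappa)$ on their respective domains.

\emph{Away from the zeros.} By \eqref{tw}, the sections $v=e^{-iS}b$ and
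$v'=e^{iS}a$ satisfy
$$(\partial+i\partial S)v=-Ua,\qquad(\db-i\db S)v'=\beta b .$$
On $\hyp\setminus\widetilde D$ we divide these equations by $\kappa\omega$ and
$\kappa\bar\omega$ respectively, and apply \eqref{iter}. Since $a=O_w(n)$ and
$b=O_w(\kappa^{-2r-1}n)$, we get $v=O_w(n/\kappa)$ and
$v'=O_w(\kappa^{-2r-2}n)$. Now $\db a=\beta v$ and $\partial b=-Uv'$. Using
\eqref{match}, we conclude that
\begin{equation}\label{outer}
\db\hat a=O_w(n/\kappa),\qquad\partial\hat b=O_w(n/\kappa^2)
\qquad\text{on }\hyp\setminus\widetilde D .
\end{equation}

\emph{Near the zeros.} Lemma \ref{interior}(b), applied to
$(a^\sharp,b^\sharp)$, gives $\db a^\sharp=O_{L^2}(\kappa^{-3/4}n)$ on $\Delta$.
With \eqref{outer}, this shows that $\db\hat a=O_w(\kappa^{-3/4}n)$ on all of
$\hyp$. Let $f=\Pi\hat a$ be the holomorphic projection for $N_r$. By
Lemma \ref{bundle}(b),
\begin{equation}\label{proj}
f=O_{W^k}(n)\ \text{ for all }k,\qquad\hat a-f=O_w(\kappa^{-3/4}n).
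\end{equation}
Near $\widetilde D$, the interior estimate for $\db$ improves the second bound
to $\hat a-f=O_{W^1}(\kappa^{-3/4}n)$. By Lemma \ref{interior}(a), we have near
$\widetilde D$
$$\partial\hat b=-e^{iS}U_r\hat a=-e^{iS}U_rf+O_{W^{-1}}(\kappa^{-3/2}n).$$
The critical points of $S_0$ are non-degenerate and have signature zero.
Stationary phase and \eqref{outer} therefore give, on all of $\hyp$,
\begin{equation}\label{delta}
\partial\hat b=-\frac1\kappa\sum_{p\in\widetilde D}
c_p\,e^{iS(p)}U_r(p)f(p)\,\delta_p+O_w(\kappa^{-3/2}n).
\end{equation}
Here the constants $c_p$ are positive and depend only on the orbit of $p$.

\emph{Positivity.} Multiply \eqref{delta} by $\bar f$ and integrate over $\hyp$.
The left side gives zero, because $\partial\bar f=0$. Hence
$$\sum_{p\in\widetilde D}c_p\,e^{iS(p)}U_r(p)|f(p)|^2=O(\kappa^{-1/2}n^2).$$
By \eqref{sector} and the choice of the signs $s_p$, this implies
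$\sum|f(p)|^2=O(\kappa^{-1/2}n^2)$. Lemma \ref{bundle}(c) now gives
$\|f\|=O(\kappa^{-1/4}n)$. So $\hat a=O_w(\kappa^{-1/4}n)$ by \eqref{proj}. Also
$\partial\hat b=O_w(\kappa^{-5/4}n)$ by \eqref{delta}, and hence
$\hat b=O_w(\kappa^{-5/4}n)$ by Lemma \ref{bundle}(b). This is the promised
improvement of \eqref{hyp}.

\emph{Conclusion.} It follows that \eqref{hyp} holds for every power $n$. By
Lemma \ref{interior}(b), the pair $(a,b)$ on $\hyp\setminus\widetilde D$ and the
pair $(a^\sharp,b^\sharp)$ on $\Delta$ are $O_{L^2}(\kappa^{-s})$ for all $s$.
Interpolating with the polynomial bounds, the same holds in every $W^k$. On
$\Delta$ we recover $(a,b)$ from $(a^\sharp,b^\sharp)$ by \eqref{lap1} and
\eqref{lap2}, losing only a fixed power of $\kappa$. Thus $\|a\|+\|b\|\to0$,
contrary to the normalisation. \qed

\section{The Fuglede--Kadison determinant}

We now transfer the estimate of the previous section to the self-adjoint
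operator $H$.

\begin{thm}\label{det}
Let $\theta$ and $\ce$ be as in Theorem \ref{carleman}. For every real
$E\notin\ce$,
$$\int_{|t-E|<1}\log\frac1{|t-E|}\,d\mu(t)<\infty .$$
In particular $\mu([E-\epsilon,E+\epsilon])=o(1/\log(1/\epsilon))$, and every
eigenvalue of $H$ lies in $\ce$.
\end{thm}

\begin{proof}
Let $\phi$ be as in \eqref{carl}, and put $H_z=e^{z\phi}He^{-z\phi}$ for
$|\re z|<3$. Since $d\phi$ is invariant, these operators commute with the
magnetic translations. Choose $c$ very large. By \eqref{CT},
$(H_z+c)^{-2}=e^{z\phi}Ae^{-z\phi}$ is then holomorphic in $z$, both in the norm
and in the trace norm of $\cm$. Put
$$B_z=1-(E+c)^2(H_z+c)^{-2}=\frac{H_z+2c+E}{H_z+c}\cdot\frac{H_z-E}{H_z+c}.$$
At $z=1$ the first factor is invertible, and the second is bounded below by
\eqref{carl}. So $B_1$ is bounded below.

For $0<\epsilon\le1$ define
$$u_\epsilon(z)=\tr\log\frac{B_z^*B_z+\epsilon}{1+\epsilon}.$$
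Writing $B'$ for $dB_z/dz$, we compute
$$\partial_z\partial_{\bar z}u_\epsilon=\epsilon\tr\big(
(B^*B+\epsilon)^{-1}B'^*(BB^*+\epsilon)^{-1}B'\big)\ge0 .$$
Conjugation by the unitary $e^{iy\phi}$ preserves $\cm$ and its trace, so
$u_\epsilon$ depends only on $\re z$. It is therefore convex on the real axis,
and
$$u_\epsilon(0)\ge2u_\epsilon(1)-u_\epsilon(2).$$
We have $u_\epsilon(2)\le\tr|B_2^*B_2-1|$. Since $B_1$ is bounded below, we also
have $u_\epsilon(1)\ge-C\tr|B_1^*B_1-1|$. So $u_\epsilon(0)$ is bounded below
uniformly in $\epsilon$. Letting $\epsilon\to0$, we obtain
$$\int\log\Big|1-\frac{(E+c)^2}{(t+c)^2}\Big|\,d\mu(t)>-\infty .$$
The positive part of the integrand is integrable, since $\tr A<\infty$. The
theorem follows.
\end{proof}

\section{The Ten Dry Martini Problem}

\subsection{Absence of Cantor spectrum}
We are ready to prove the main theorem.

\begin{thm}\label{main}
Let $\theta$ be irrational. Let $\co$ be the open set of Theorem \ref{ae}, and
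let $\ce$ be the finite set of Theorem \ref{carleman}. Then
$$\overline{\co}\subset\spec(H)\subset\overline{\co}\cup\ce .$$
The spectrum is purely absolutely continuous on $\co$, the set
$\spec(H)\setminus\co$ has Lebesgue measure zero, and all eigenvalues lie in
$\ce$.
\end{thm}

\begin{proof}
Only the second inclusion remains to be proved. Let
$E\in\spec(H)\setminus\overline{\co}$. By Theorem \ref{ae}, there is a compact
interval $I$, with $E$ in its interior, such that $\spec(H)\cap I$ has measure
zero.

By Theorem \ref{hall}(b), the gaps of length less than $\delta$ which meet $I$
have total length at most
$$C\sum_{k\ge0}2^{-k}\delta\log^2(2^{k+1}/\delta)\le C\delta\log^2(1/\delta).$$
Remove the other gaps from $I$. There remain at most $C\log^2(1/\delta)$
intervals, whose total length obeys the same bound as above. Hence
\begin{equation}\label{thin}
\text{a $\delta$-separated subset of $\spec(H)\cap I$ has at most
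$C\log^2(1/\delta)$ points.}
\end{equation}

We claim that for every large $t$ there are $E'\in\spec(H)$ and $\epsilon$ with
$$|E'-E|\le3e^{-t},\qquad e^{-2t}\le\epsilon\le e^{-t},$$
such that $\{x:\epsilon<|x-E'|<2\epsilon\}$ contains no spectrum. Suppose not.
Put $\epsilon_j=10^{-j}e^{-t}$ for $0\le j\le k=\lfloor t/3\rfloor$, so that
$\epsilon_k\ge e^{-2t}$. Start from the single point $E$. At stage $j$, add for
each point already chosen a point of the spectrum at a distance between
$\epsilon_j$ and $2\epsilon_j$ from it. All the points stay within $3e^{-t}$ of
$E$. Two points whose histories first differ at stage $j$ are at distance at
least $\epsilon_j-4\sum_{i>j}\epsilon_i\ge\epsilon_j/2$. We obtain $2^{k+1}$
points separated by $e^{-2t}/2$. For large $t$ this contradicts \eqref{thin},
and the claim is proved.

Since $E'$ lies in the spectrum, Theorem \ref{hall}(a) gives
$$0<\mu([E'-\epsilon,E'+\epsilon])=n+m\theta,\qquad|m|\le C_0t,$$
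with $C_0$ independent of $t$. Let $q$ be a large denominator in the continued
fraction expansion of $\theta$, and choose $t=(q-1)/C_0$. Then $|m|<q$. By the
best approximation property of continued fractions, $n+m\theta\ge1/2q$. Thus,
along a sequence $t\to\infty$,
$$\mu([E-4e^{-t},E+4e^{-t}])\ge\frac1{2(C_0t+1)} .$$
By Theorem \ref{det} this is possible only if $E\in\ce$.
\end{proof}

\begin{cor}\label{tdmp}
Whatever the flux, no compact interval meets $\spec(H)$ in a Cantor set. In
particular the Ten Dry Martini conjecture is false for smooth potentials.
\end{cor}

\begin{proof}
Suppose that $\theta$ is irrational and that $\spec(H)\cap I$ is a Cantor set.
This set is uncountable, so the interior of $I$ contains a point of
$\spec(H)\setminus\ce$. It therefore meets $\co$, and $\spec(H)\cap I$ contains
an interval, which is absurd. If $\theta$ is rational, Lemma \ref{label} shows
that only finitely many gaps meet $I$, as was already known \cite{CHMM}.
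\end{proof}

Every cocompact Fuchsian group has a torsion-free subgroup of finite index. So
the corollary also covers the magnetic Schr\"odinger operators on orbifolds
considered in \cite{MM}.

\subsection{Splitting a Landau level}
Take the Poincar\'e metric on the upper half-plane, a constant field $B>1/2$,
and $V=0$. Then we may take $h=y^{2B}$, and the recursion of Section 5 gives
$$\beta_jU_j=\frac{E-E_j}{4y^2},\qquad E_j=(2j+1)B-j(j+1).$$
If $B-\frac12$ is not an integer, the condition $j\le r$ means that
$j<B-\frac12$. So $\ce$ is exactly the set of Landau levels \cite{Com}, and it
cannot be omitted from Theorem \ref{main}. We finish by showing that the number
of gaps is unbounded in every neighbourhood of this Hamiltonian.

\begin{prop}\label{many}
Let $H_0$ be the Hamiltonian just described, with $\theta=(2g-2)B$ irrational.
For every $k$ there is a smooth invariant potential $V$ such that, for all small
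$t>0$, the operator $H_0+tV$ has at least $k$ gaps within $O(t)$ of the lowest
Landau level.
\end{prop}

\begin{proof}
The projection $\Pi$ onto the lowest level lies in $\cb$. By \cite{RTV},
$C^*_r(\Gamma,\sigma)$ is simple, and has a unique quasitracial state and strict
comparison. The range of the trace on $K_0$ is dense in $\real$. Hence
$\Pi\cb\Pi$ contains non-zero orthogonal projections $Q_1,\dots,Q_{k+1}$.

The Toeplitz operators $\Pi V\Pi$ are norm dense in $\Pi\cb\Pi$, by the
following argument, familiar from Berezin quantisation \cite{Ra}. Let $e_z$ be
the reproducing kernels in a holomorphic frame, and put
$$k_{z,w}=\sum_\gamma T_\gamma|e_z\rangle\langle e_w|T_\gamma^* .$$
By Cauchy's formula, $e_z=\Pi u_z$ with $u_z$ compactly supported and locally
antiholomorphic in $z$. So $k_{z,w}$ lies in $\Pi\cb\Pi$ and is holomorphic in
$(\bar z,w)$. These elements span a dense subspace, and
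$\Pi V\Pi=\int_FV(z)k_{z,z}h(z)\,d{\rm vol}$. A bounded functional which
annihilates all Toeplitz operators therefore annihilates all $k_{z,z}$, hence
all $k_{z,w}$, and so is zero.

Choose a real $V$ with $\|\Pi V\Pi-\sum_jjQ_j\|<\frac14$. Near $B$, the spectrum
of $H_0+tV$ is within Hausdorff distance $O(t^2)$ of $B+t\spec(\Pi V\Pi)$, and
the result follows.
\end{proof}

\begin{rems*}
We have not shown that the gaps cannot accumulate, nor that the closed null set
$\spec(H)\setminus\co$ carries no singular continuous spectrum. The Carleman
estimate uses the smoothness of the coefficients and the structure of a second
order scalar operator. So the problem remains open for rough potentials and for
the general elliptic operators of \cite{MM}.
\end{rems*}

\begin{conj*}
The Hamiltonian $H$ has no singular continuous spectrum, and only finitely many
of its gaps meet any bounded interval.
\end{conj*}

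\end{document}
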